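\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title[The Thomas conjecture for spheres in K3 surfaces]{The Thomas conjecture for almost calibrated Lagrangian spheres in K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an embedded, almost calibrated Lagrangian sphere in any Ricci-flat K3 surface is Hamiltonian isotopic to a special Lagrangian if and only if it is stable, where stability is defined by exact triangles in the Fukaya category. We also show that every embedded, almost calibrated Lagrangian sphere is a vanishing cycle and has a Harder--Narasimhan filtration by special Lagrangian spheres. No symmetry is assumed. The proofs use a continuity method in which Lagrangians are pseudoholomorphic curves.
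\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Context}

A basic problem in Calabi--Yau geometry is to decide which Lagrangians can be deformed into special Lagrangians. Thomas \cite{Tho01} conjectured that the Hamiltonian isotopy class of a graded Lagrangian contains a special Lagrangian exactly when it contains no graded connected sum $L_1\#L_2$ in which the phase of $L_1$ is at least that of $L_2$. Thomas--Yau \cite{TY02} proposed to find the special Lagrangian by mean curvature flow. Joyce \cite{Joy15} replaced connected sums by exact triangles in the Fukaya category, and predicted that unstable Lagrangians decompose into special ones. Li \cite{Li22} developed this picture for almost calibrated Lagrangians.

Lotay--Oliveira \cite{LO20} proved versions of the Thomas and Thomas--Yau conjectures for circle-invariant spheres in Gibbons--Hawking spaces, where the problem reduces to one about plane curves. They later obtained a decomposition into special Lagrangians in the same setting \cite{LO23}. Much less is known without symmetry. Lotay--Schulze--Sz\'ekelyhidi \cite{LSS22} showed that the flow of a sphere which is stable in the sense of Thomas--Yau cannot form a neck pinch. Kapota--Solomon \cite{KS26} derive Joyce's picture from conjectures on special Lagrangians with boundary. Stoppa \cite{Sto26} used mirror symmetry to show, for particular spheres in particular K3 surfaces, that Bridgeland stability implies isomorphism to a special Lagrangian in the Fukaya category.

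On a K3 surface special Lagrangians are complex curves after hyperk\"ahler rotation, so it is known which homology classes contain one. The difficulty is that a homology class can contain infinitely many Hamiltonian isotopy classes of spheres \cite{Sei99}, and these have not been classified. The classifications in $T^*S^2$ \cite{Hin12} and in $A_n$ Milnor fibres \cite{Wu14} rely on foliations by holomorphic spheres in a compactification, which K3 surfaces do not have. Donaldson \cite{Don00} asked whether every Lagrangian sphere in a projective manifold is a vanishing cycle. Sheridan--Smith \cite{SS20} proved this up to isomorphism in the Fukaya category for certain K3 surfaces, and asked whether isomorphic spheres can fail to be Hamiltonian isotopic.

\subsection*{Main results}

Throughout, $X$ is a K3 surface with a Ricci-flat K\"ahler form $\omega$ and a holomorphic volume form $\Omega=\omega_1+i\omega_2$, normalized so that $(\omega_1,\omega_2,\omega)$ is a hyperk\"ahler triple. We write $\cF$ for the derived Fukaya category of $(X,\omega)$, and $\Lambda\subset H_2(X,\Z)$ for the lattice of classes on which $\omega$ vanishes.

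\begin{definition}
The angle $\theta_L$ of an oriented Lagrangian $L$ is defined by $\Omega|_L=e^{i\theta_L}\mathrm{vol}_L$. A \emph{positive sphere} is an embedded oriented Lagrangian sphere with $\omega_1|_L>0$. We grade it by taking $\theta_L\in(-\pi/2,\pi/2)$. Its phase is $\tau(L)=\arg\int_L\Omega\in(-\pi/2,\pi/2)$.
\end{definition}

An embedded Lagrangian sphere is almost calibrated, meaning that its angle varies by less than $\pi$, exactly when it is positive after multiplying $\Omega$ by a unit complex number.

An object $E$ of $\cF$ is an \emph{iterated extension} of positive spheres $S_1,\dots,S_n$, where $n\geq1$, if there are exact triangles $E_{i-1}\to E_i\to S_i$ with $E_0=0$ and $E_n=E$. To such a presentation we attach the class $[E]=\sum[S_i]$ and its phase $\tau(E)$.

\begin{definition}[Stability]
A positive sphere $L$ is \emph{unstable} if there is an exact triangle $L_1\to L\to L_2$ in which $L_1$ is a positive sphere, $L_2$ is an iterated extension of positive spheres, $[L]=[L_1]+[L_2]$, and
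\[
\tau(L_1)\geq\tau(L_2).
\]
Otherwise $L$ is \emph{stable}.
\end{definition}

\subsubsection*{Thomas conjecture}
Our main result is the following.

\begin{theorem}\label{thm:main}
A positive sphere in $X$ is Hamiltonian isotopic to a special Lagrangian if and only if it is stable. The special Lagrangian is then unique.
\end{theorem}

If $L_1$ and $L_2$ meet at one point, their graded connected sum fits into an exact triangle $L_1\to L_1\#L_2\to L_2$. When $\Lambda$ is negative definite these triangles suffice, as in Thomas's original formulation.

\begin{theorem}\label{thm:sum}
Suppose that $\Lambda$ is negative definite, and rotate $\Omega$ slightly if necessary so that $\omega_1$ vanishes on no class of square $-2$ in $\Lambda$. Then a positive sphere is unstable if and only if it is Hamiltonian isotopic to a graded connected sum $L_1\#L_2$ of two positive spheres which meet at one point and satisfy $\tau(L_1)\geq\tau(L_2)$.
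\end{theorem}

\subsubsection*{Harder--Narasimhan filtrations}
Theorem \ref{thm:main} follows from two results which apply to stable and unstable spheres alike. The first is the decomposition predicted by Joyce.

\begin{theorem}\label{thm:HN}
Every positive sphere $L$ is an iterated extension of special Lagrangian spheres $S_1,\dots,S_n$ with $\sum[S_i]=[L]$ and
\[
\sup\theta_L\geq\tau(S_1)\geq\dots\geq\tau(S_n)\geq\inf\theta_L.
\]
\end{theorem}

\subsubsection*{Vanishing cycles}
The second answers the questions of Donaldson and Sheridan--Smith for positive spheres in K3 surfaces.

\begin{theorem}\label{thm:rigid}
\begin{enumerate}
\item[(a)] Every positive sphere $L$ is a vanishing cycle. More precisely, there is a path of hyperk\"ahler structures with $[\omega]$ fixed, from the given one to a K3 surface with one node, along which $L$ is transported to the special Lagrangian sphere that collapses to the node.
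\item[(b)] Two homologous positive spheres which are isomorphic in $\cF$ are Hamiltonian isotopic.
\end{enumerate}
\end{theorem}

\begin{remark}
We prove nothing about mean curvature flow, about higher genus, or about spheres which are not almost calibrated. We also do not claim that the isotopies in Theorems \ref{thm:main} and \ref{thm:rigid} pass through positive spheres.
\end{remark}

\subsection*{Outline of the proofs}

\subsubsection*{Continuity method}
Extend the angle of a positive sphere $L$ to a function $f:X\to(-\pi/2,\pi/2)$. The Lagrangians with angle $f$ are the holomorphic curves of an almost complex structure tamed by $\omega_1$. We deform $f$ to a constant, leaving one constant free. The maximum principle then gives openness, and Gromov compactness controls the limits. A continuity method for the Lagrangian angle was proposed by Li \cite{Li22}, and the use of pseudoholomorphic curves to isotope Lagrangian surfaces goes back to Eliashberg--Polterovich \cite{EP93}.

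\subsubsection*{Walls}
Along a generic path the sphere can only degenerate onto two embedded spheres, possibly with multiplicities. We identify all the nearby spheres as iterated Dehn twists of these two, using a symmetry of the quadric $z\cdot z=t^2$ in place of gluing analysis. Following a filtration across these walls proves Theorem \ref{thm:HN}.

\subsubsection*{Signs}
A wall met by the continuity method need not destabilize $L$, so we must show that the wall crossings cancel when $L$ is stable. Floer cohomology attaches to $L$ a sign for each of a certain set of $(-2)$-classes. These signs determine a path in the period domain, and we prove by induction that $L$ is its vanishing cycle. The algebraic models for this step are Dyer's lifts of Coxeter group elements to braids (see \cite{Gob18}) and the description of real bricks by Dana--Speyer--Thomas \cite{DST23}.

\subsection*{Summary}
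\begin{itemize}
\item Section \ref{sec:floer} fixes notation and collects the Floer theory we need.
\item Section \ref{sec:cont} sets up the continuity method, and Section \ref{sec:walls} analyses its walls.
\item Section \ref{sec:HN} proves Theorem \ref{thm:HN}.
\item Section \ref{sec:signs} defines the signs, and Section \ref{sec:vanishing} proves Theorem \ref{thm:rigid}.
\item Section \ref{sec:thomas} deduces Theorems \ref{thm:main} and \ref{thm:sum}.
\end{itemize}

\section{Positive spheres and Floer theory}\label{sec:floer}

\subsection{Definitions}

We identify $H_2(X)$ with $H^2(X)$ and denote the pairing by a dot. A \emph{root} is a class $\delta\in\Lambda$ with $\delta^2=-2$. It is \emph{positive} if $\omega_1\cdot\delta>0$, and its \emph{slope} is then $\mu(\delta)=(\omega_2\cdot\delta)/(\omega_1\cdot\delta)$. We write $s_\delta(v)=v+(v\cdot\delta)\delta$. The pairing is negative definite on the orthogonal complement of the hyperk\"ahler triple, so
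\begin{equation}\label{eq:finite}
\text{only finitely many roots have $\Omega\cdot\delta$ in a given bounded set.}
\end{equation}

Let $I_1,I_2$ be the complex structures with K\"ahler forms $\omega_1,\omega_2$. Special Lagrangians of phase $\tau$ are the complex curves for $\cos\tau\,I_1+\sin\tau\,I_2$. We use standard facts about K3 surfaces from \cite{BHPV04,Huy16} and about pseudoholomorphic spheres from \cite{MS12}. We write $L\simeq L'$ for Hamiltonian isotopy, and recall that every isotopy of Lagrangian spheres is Hamiltonian.

Let $\cK$ be the convex set of smooth $2$-forms $\kappa$, not necessarily closed, with $\kappa(v,I_2v)>0$ for all $v\neq0$. It carries the $C^\infty$ topology unless we say otherwise, and it is preserved by adding function multiples of $\omega_1$ and $\omega$. For a positive sphere $L$ we define the function
\[
\kappa_L=\kappa|_L/\omega_1|_L .
\]
For example, $(\omega_2)_L=\tan\theta_L$, which we call the slope of $L$.

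The wedge product is positive definite on the span of $\omega_1,\kappa,\omega$. We can therefore write $\kappa=a\hat\kappa+b\omega_1+e\omega$, where $a>0$ and $(\omega_1,\hat\kappa,\omega)$ is a hyperk\"ahler triple on each tangent space. On a positive Lagrangian plane with angle $\hat\theta$ for this triple, $\kappa/\omega_1=a\tan\hat\theta+b$. Hence the positive Lagrangian planes on which $\kappa$ vanishes are exactly the complex lines of an almost complex structure $J_\kappa$. It is tamed by $\omega_1$, it has $c_1=0$, and its anti-invariant $2$-forms are spanned by $\kappa$ and $\omega$. We call $J_\kappa$-holomorphic curves \emph{$\kappa$-holomorphic}. Their classes lie in $\Lambda$, and the embedded $\kappa$-holomorphic spheres are the positive spheres with $\kappa_L=0$.

\subsection{The Fukaya category}

In real dimension four $\cF$ is defined by classical methods. We use the following properties, for which see \cite[\S\S8--9]{Sei15} and \cite{Sei00,Oh11,SS20}. We write $\Hom$ for $\Hom^0$.

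\begin{itemize}
\item[(F1)] The category $\cF$ is triangulated and linear over the algebraically closed Novikov field, and $\Hom^j(E,E')\cong\Hom^{2-j}(E',E)^*$.
\item[(F2)] A graded Lagrangian sphere defines an object, which up to isomorphism is invariant under Hamiltonian isotopy. Adding $\pi$ to the grading is the shift $[1]$. We have $\Hom^*(L,L)\cong H^*(S^2)$ and $\chi(L,L')=-[L]\cdot[L']$. If $L,L'$ are transverse then $\Hom^*(L,L')$ is computed by counting holomorphic strips, weighted by area, for generic almost complex structures. An intersection point with characteristic angles $\phi_1,\phi_2\in(0,\pi)$ has degree $(\phi_1+\phi_2+\theta_L-\theta_{L'})/\pi$.
\item[(F3)] The Dehn twist $T_S$ in a Lagrangian sphere $S$, graded trivially away from $S$, acts as an exact autoequivalence. We have $T_SS=S[-1]$ and an exact triangle $\Hom^*(S,L)\otimes S\to L\to T_SL$.
\end{itemize}

\begin{lemma}\label{lem:vanish}
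Let $L,L'$ be positive spheres. Then $\Hom^j(L,L')=0$ unless $0\leq j\leq2$. If $\min\kappa_L>\max\kappa_{L'}$ for some $\kappa\in\cK$, then $\Hom(L,L')=0$.
\end{lemma}

\begin{proof}
Perturb the spheres to be transverse. The first claim follows from the degree formula. By continuity along the segment from $\omega_2$ to $\kappa$, degrees can be computed using the triple $(\omega_1,\hat\kappa,\omega)$. The hypothesis gives $\hat\theta_L>\hat\theta_{L'}$ at each intersection point, so all degrees are positive.
\end{proof}

If $E$ is an iterated extension of positive spheres $S_1,\dots,S_n$, the vanishing of $\Hom^{-1}$ gives
\begin{equation}\label{eq:ends}
\Hom(S_1,E)\neq0\quad\text{and}\quad\Hom(E,S_n)\neq0.
\end{equation}

\subsection{Shrinking the lattice}

We shall often reduce to a lattice of small rank by deforming $\omega$. Similar deformations are used in \cite{HMS08,SS20}, and the last part of the next proof is a form of Fukaya's trick.

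\begin{lemma}\label{lem:shrink}
Let $\Lambda'\subset\Lambda$ be a primitive sublattice. The hyperk\"ahler triple is a smooth limit of triples $(\omega_1',\omega_2',\omega')$ whose lattice is $\Lambda'$ and for which no root is orthogonal to $\omega_1'$. Positive spheres with classes in $\Lambda'$ deform to nearby positive spheres for these triples. If two of them satisfy $\Hom(L,L')=0$, then so do their deformations, once the triple is close enough to the given one.
\end{lemma}

\begin{proof}
For the first claim, choose generic periods subject to $[\omega']\perp\Lambda'$, and apply the local Torelli theorem and Yau's theorem. A sphere deforms because $\omega'$ restricts to a small exact form on it.

For the last claim, make $L,L'$ transverse and consider a nonzero minor of the Floer differential. Let $E$ be its leading exponent. Choose $E'>E$ such that no sum of areas of strips lies in $(E,E']$. By regularity and Gromov compactness, the rigid strips of area at most $E'$ persist under the deformation, with their signs, and no others appear. So the coefficients of the deformed minor with exponents below $E'$ add up to the old leading coefficient, and the minor remains nonzero. Thus the rank of the differential cannot drop in any degree.
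\end{proof}

\section{The continuity method}\label{sec:cont}

\subsection{Openness and compactness}

Given $\kappa\in\cK$, we look for a positive sphere $L$ and a constant $c$ with $\kappa_L=c$. This says that $L$ is $(\kappa-c\omega_1)$-holomorphic.

\begin{lemma}[Openness]\label{lem:open}
A solution $(L,c)$ persists, uniquely and smoothly, under small changes of $\kappa$, and under small changes of the triple which keep $[L]$ in $\Lambda$. If $\psi\geq0$ is a function which does not vanish identically on $L$, then the derivative of $c$ in the direction $\psi\omega_1$ is positive.
\end{lemma}

\begin{proof}
Assume that $c=0$, and write $\kappa=a\,\omega(J_\kappa\cdot,\cdot)+e\omega$ with $a$ nowhere zero. Nearby Lagrangians are graphs of exact forms $du$. If $v$ is the Hamiltonian vector field of $u$, the variation of $\kappa|_L$ is
\[
(d\iota_v\kappa+\iota_vd\kappa)|_L=d(a\,du\circ J_\kappa+e\,du)+(\iota_vd\kappa)|_L=(Pu)\,\omega_1|_L.
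\]
Here $P$ is a second order elliptic operator with no zeroth order term. By the strong maximum principle, $Pu$ changes sign unless $u$ is constant. Since $P$ has index zero, $(u,\dot c)\mapsto Pu-\dot c$ is an isomorphism when $u$ is taken modulo constants. The implicit function theorem gives the first claim. Finally, $Pu+\psi=\dot c$ is impossible if $\dot c\leq0$.
\end{proof}

\begin{lemma}[Compactness]\label{lem:compact}
For solutions in a fixed class $\alpha$, the constant $c$ is bounded, locally uniformly in $\kappa$ for the $C^0$ topology. If $\kappa_n\to\kappa$, then solutions for $\kappa_n$ subconverge to a $(\kappa-c\omega_1)$-holomorphic stable map of genus zero, for some $c$. Either the limit is embedded and the convergence is smooth, or its image is reducible and contains an embedded sphere whose class $\gamma$ satisfies $\alpha\cdot\gamma<0$.
\end{lemma}

\begin{proof}
Write $\kappa=a\omega_2+\xi+b\omega_1+e\omega$ with $\xi$ anti-self-dual. Since $\kappa\in\cK$, the comass of $\xi$ is at most $(1-\eta)a$ for some $\eta>0$. The equation reads
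\[
a\sin\theta_L+\xi(TL)=(c-b)\cos\theta_L.
\]
If $c$ is large and positive, then $\sin\theta_L\geq-1+\eta$ and $\cos\theta_L=O(1/c)$. So $\tan\theta_L$ is uniformly large, contradicting $\int_L\tan\theta_L\,\omega_1=\omega_2\cdot\alpha$. Negative $c$ is treated in the same way.

Gromov compactness now applies. By adjunction, a simple sphere $C$ has $C^2\geq-2$, with equality exactly when it is embedded. An irreducible limit is therefore simple and embedded, since $\alpha^2=-2$. In a reducible limit some component $C$ has $\alpha\cdot C<0$, and positivity of intersections forces $C^2<0$.
\end{proof}

The same proof applies to a convergent sequence of hyperk\"ahler triples.

\begin{lemma}\label{lem:rankone}
Let $\alpha$ be a positive root. Any two positive spheres $L,L'$ in class $\alpha$ satisfy $\Hom(L,L')\neq0$. For every $\kappa\in\cK$ there is a $(\kappa-c\omega_1)$-holomorphic stable map of genus zero in class $\alpha$, for some $c$.
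\end{lemma}

\begin{proof}
Suppose first that $\Lambda=\Z\alpha$. Then curves in class $\alpha$ are irreducible, so solutions can be continued along any path in $\cK$. By Riemann--Roch, $\alpha$ contains a special Lagrangian sphere $S$, which is unique because $\alpha^2<0$. It is the solution for $\omega_2$, so every $\kappa$ has a solution. Any positive sphere $L$ is a solution for $\omega_2-F\omega_1$, where $F$ extends $\tan\theta_L$ to $X$. So $L$ is isotopic to $S$ through positive spheres. The general case follows from Lemma \ref{lem:shrink}, with $\Lambda'=\Z\alpha$, and Lemma \ref{lem:compact}.
\end{proof}

\subsection{Generic families}

\begin{lemma}[Transversality]\label{lem:generic}
Let $\kappa_m$ be a smooth family in $\cK$ with $d\leq2$ parameters, and let $U\subset X$ be open. For a residual set of smooth functions $\varphi$ vanishing outside $U$, and for every $m$, at most $d$ simple $(\kappa_m+\varphi\omega_1)$-holomorphic spheres meet $U$. If $U=X$ and there are two such spheres, their union is immersed with only transverse double points.
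\end{lemma}

\begin{proof}
Consider $l$-tuples of distinct simple spheres meeting $U$, with classes in $\Lambda$. Give the $i$th sphere an extra small parameter $\varrho_i$, and use for it the almost complex structure whose anti-invariant forms are spanned by $\kappa_m+\varphi\omega_1$ and $\omega+\varrho_i\omega_1$. Integrating the second form shows that $\varrho_i=0$ for every solution.

We claim that the universal linearized operator is onto. Take an element of its cokernel, and consider its component on one sphere $u$. This annihilates tangential $(0,1)$-forms, because $H^1(TS^2)=0$. Near an embedded point of $u$ which lies in $U$ and on no other sphere, the normal part of the Cauchy--Riemann equation is the pair of equations $u^*\omega=0$ and $u^*(\kappa_m+\varphi\omega_1)=0$. So the component is given there by two functions $(\rho_1,\rho_2)$. Varying $\varphi$ gives $\rho_2=0$. Then $\int\rho_1\,d(\iota_v\omega)=0$ for all variations $v$ supported near the point, so $\rho_1$ is constant there. The pair $(1,0)$ comes from a global element of the cokernel of the linearization at $u$, because $\int u^*\omega$ is a homological invariant. By unique continuation our component is a multiple of this element. Varying $\varrho_i$ shows that the multiple is zero, since $\int u^*\omega_1>0$.

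By the Sard--Smale argument of \cite[\S3.2]{MS12}, for generic $\varphi$ the space of unparametrized tuples is regular of dimension $d+l-2l$. Hence $l\leq d$. A sphere with $k_i$ critical points, counted with multiplicity, has normal bundle of degree $-2-k_i$. Its linearization therefore has cokernel of dimension at least $2k_i+2$ (see \cite{IS99}). Regularity requires $\sum(2k_i+2)\leq d+l$, so both spheres are immersed when $l=2$.

Let $l=2$ and $U=X$. Near a regular pair the universal space projects diffeomorphically to the space of functions. Having only transverse double points is an open condition, so it remains to prove that it is dense. At a multiple point, each local branch is a leaf of a local foliation by holomorphic discs. By Sard's theorem we can choose nearby leaves which meet only in transverse double points. Each new leaf is Lagrangian, so it is the graph of an exact form $du$ over the old branch. Cut off $u$ on an annulus. A small change of $\varphi$ near these annuli makes the resulting Lagrangians holomorphic.
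\end{proof}

\begin{definition}
A form $\kappa$ is \emph{generic} if each $\kappa-c\omega_1$ has at most one simple sphere. A smooth path $\kappa_s$ is \emph{generic} if the family $\kappa_s-c\omega_1$ satisfies the conclusions of Lemma \ref{lem:generic} for $d=2$ and $U=X$, and $\kappa_s$ is generic for a dense set of $s$ including the endpoints.
\end{definition}

By Lemma \ref{lem:generic}, generic forms and generic paths are dense.

\subsection{Slope functions}

\begin{proposition}\label{prop:slope}
For each positive root $\alpha$ there is a function $c_\alpha:\cK\to\R$, continuous for the $C^0$ topology, with the following properties.
\begin{enumerate}
\item[(a)] Every positive sphere $L$ in class $\alpha$ satisfies $\min\kappa_L\leq c_\alpha(\kappa)\leq\max\kappa_L$.
\item[(b)] We have $c_\alpha(\kappa)=c$ if and only if $\kappa-c\omega_1$ is a smooth limit of forms which admit an embedded holomorphic sphere in class $\alpha$.
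\item[(c)] For any function $\varphi$ we have $\min\varphi\leq c_\alpha(\kappa+\varphi\omega_1)-c_\alpha(\kappa)\leq\max\varphi$.
\item[(d)] If $\kappa$ is closed, then $c_\alpha(\kappa)=(\kappa\cdot\alpha)/(\omega_1\cdot\alpha)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For generic $\kappa$ the stable map of Lemma \ref{lem:rankone} is irreducible, hence embedded. Its constant $c$ satisfies (a) by Lemmas \ref{lem:vanish} and \ref{lem:rankone}. So it is unique, and we call it $c_\alpha(\kappa)$. Since $c$ is locally bounded, $\omega_1\geq C^{-1}\mathrm{vol}$ on this sphere, with $C$ locally uniform in the $C^0$ topology. Applying (a) to this sphere and another generic form $\kappa'$ gives $|c_\alpha(\kappa')-c_\alpha(\kappa)|\leq C\|\kappa'-\kappa\|_{C^0}$. Thus $c_\alpha$ extends continuously to $\cK$, and (a)--(c) follow by approximation. For (d), integrate $\kappa-c_\alpha\omega_1$ over a limiting stable map.
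\end{proof}

We write $L_\alpha(\kappa)$ for the embedded $(\kappa-c_\alpha(\kappa)\omega_1)$-holomorphic sphere in class $\alpha$, when it exists. It is unique because $\alpha^2<0$. It exists on an open subset of $\cK$, on which its Hamiltonian isotopy class is locally constant. For generic $\kappa$ it always exists, and distinct roots have distinct values $c_\alpha(\kappa)$. By Lemma \ref{lem:vanish},
\begin{equation}\label{eq:order}
\Hom(L_\delta(\kappa),L_{\delta'}(\kappa))\neq0\quad\Longrightarrow\quad c_\delta(\kappa)\leq c_{\delta'}(\kappa).
\end{equation}

\begin{proposition}[Generic degenerations]\label{prop:degen}
Let $\kappa$ lie on a generic path, let $c\in\R$, and consider the positive roots $\delta$ with $c_\delta(\kappa)=c$. One of the following holds.
\begin{enumerate}
\item[(a)] The spheres $L_\delta(\kappa)$ exist and are pairwise disjoint.
\item[(b)] There are two embedded $(\kappa-c\omega_1)$-holomorphic spheres $A,B$ which meet transversely in at least one point, and each $\delta$ is a nonnegative integer combination of $[A]$ and $[B]$.
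\end{enumerate}
\end{proposition}

\begin{proof}
Each $\delta$ is represented by a stable map which is a limit of embedded spheres $L_n$. It suffices to show that if its image $C=C_1\cup C_2$ is reducible, then both components are embedded.

Suppose that $C_1$ has a double point. Separate the two branches there to obtain a connected curve $\hat C$. Gluing copies $\hat C_j$, $j\in\Z$, in a chain gives an infinite cyclic cover of $C$, in which consecutive copies of $C_1$ meet once. It extends to a cover of a regular neighbourhood of $C$, with deck transformation $g$.

The stable map has simply connected domain, so it lifts to an effective cycle $Z=Z_0+\dots+Z_m$ with connected support, where $Z_j$ is supported on $\hat C_j$ and $Z_0,Z_m\neq0$. Both $Z_0$ and $Z_m$ contain their copy of $C_1$. This is clear if $m=0$, and follows from connectedness otherwise. Hence $Z\cdot g^{m+1}Z>0$. But for large $n$ the sphere $L_n$ has a lift homologous to $Z$, and distinct lifts of an embedded sphere are disjoint. This is a contradiction.
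\end{proof}

\section{Walls}\label{sec:walls}

\subsection{Extensions of two spheres}\label{ss:pairs}

Call two positive spheres $A,B$ a \emph{pair} if $\Hom^*(A,B)$ is concentrated in degree one and has dimension $k=[A]\cdot[B]\geq1$. The spheres in Proposition \ref{prop:degen}(b) form a pair, by the degree formula. A \emph{root of the pair} is a root $\alpha=a[A]+b[B]$ with integers $a,b\geq0$, so that
\begin{equation}\label{eq:root}
a^2+b^2-kab=1.
\end{equation}
Its \emph{height} is $a+b$. A positive sphere $E$ in class $\alpha$ has \emph{type $(A,B)$} if there is an exact triangle $A^a\to E\to B^b$, and \emph{type $(B,A)$} if there is an exact triangle $B^b\to E\to A^a$. The spheres $A$ and $B$ have both types.

\begin{lemma}\label{lem:homs}
Let $E,E'$ have distinct classes $a[A]+b[B]$ and $a'[A]+b'[B]$. Then $\Hom(E,E')\neq0$ in each of the following cases.
\begin{enumerate}
\item[(a)] Both have type $(A,B)$, we have $ab'>a'b$, and $(a',b)\neq(0,0)$.
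\item[(b)] The sphere $E$ has type $(A,B)$, the sphere $E'$ has type $(B,A)$, and $b,b'\geq1$.
\end{enumerate}
Consequently, if $E,E'$ form a pair and each has one of the two types, then their classes are $[A]$ and $[B]$.
\end{lemma}

\begin{proof}
(a) Maps $A^a\to A^{a'}$ and $B^b\to B^{b'}$ extend to a morphism of triangles when one linear equation in $\Hom^1(B^b,A^{a'})$ holds. Since $\Hom^{-1}$ vanishes, a nonzero solution gives a nonzero map $E\to E'$. The solution space has dimension at least $aa'+bb'-ka'b$. By \eqref{eq:root} this equals $(a'+b(ab'-a'b))/a$, which is positive.

(b) The maps $\Hom(B^b,B^{b'})\to\Hom(B^b,E')\to\Hom(E,E')$ are injective, again because $\Hom^{-1}$ vanishes.
\end{proof}

Suppose that $\alpha$ has height at least two. It pairs negatively with $[A]$ or $[B]$, say with $[A]$. Then $\alpha'=s_{[A]}\alpha=a'[A]+b[B]$ with $a'=kb-a<a$. Since $aa'=b^2-1\geq0$, the class $\alpha'$ is a root of the pair of smaller height. The next lemma is a form of the Bernstein--Gelfand--Ponomarev reflection.

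\begin{lemma}\label{lem:BGP}
Let $L,L'$ be positive spheres in the classes $\alpha,\alpha'$. If $L=T_A^{-1}L'$ and $L'$ has type $(B,A)$, then $L$ has type $(A,B)$. If $L=T_AL'$ and $L'$ has type $(A,B)$, then $L$ has type $(B,A)$.
\end{lemma}

\begin{proof}
In the first case, (F3) gives exact triangles $A^{a'}\to(T_A^{-1}B)^b\to L$ and $A^{kb}\to(T_A^{-1}B)^b\to B^b$. Since $\Hom(A,B)=0$, the map from $A^{a'}$ factors through $A^{kb}$. The octahedral axiom gives a triangle $C\to L\to B^b$, where $C$ is the cone of $A^{a'}\to A^{kb}$. So $C\cong A^{a+j}\oplus A^j[1]$ for some $j$. The vanishing of negative degree morphisms from $A$ to $L$ and $B$ forces $j=0$. The second case is dual.
\end{proof}

We define two Lagrangian spheres $E_\alpha(A,B)$ and $E_\alpha(B,A)$ for each root of the pair. In height one, both are the sphere $A$ or $B$ in that class. Otherwise, if $\alpha\cdot[A]<0$, set
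\begin{equation}\label{eq:E}
E_\alpha(A,B)=T_A^{-1}E_{\alpha'}(B,A),\qquad E_\alpha(B,A)=T_AE_{\alpha'}(A,B),
\end{equation}
and exchange the roles of $A$ and $B$ if $\alpha\cdot[B]<0$. Both rules apply only when $k=1$, and then the proof of Theorem \ref{thm:wall} works with either. If $A$ and $B$ meet once, $E_{[A]+[B]}(A,B)$ is the connected sum $A\#B$ \cite{Sei99}. Up to Hamiltonian isotopy, these spheres depend only on the Hamiltonian isotopy classes of $A$ and $B$.

\subsection{The local model}

Write $T^*S^2=\{(q,p)\in\R^3\times\R^3:|q|=1,\ q\cdot p=0\}$, with $\omega=-d(p\cdot dq)$, and let $\nu$ be the pullback of the area form of $S^2$. The next lemma is an explicit form of the known relation between Dehn twists and simultaneous resolution (see \cite{Sei08}).

\begin{lemma}\label{lem:model}
There is a $2$-form $\sigma_0$ on $T^*S^2$ which vanishes on the zero section and on the fibres, and satisfies $(\sigma_0+i\omega)^2=0$, with the following property. Put $\sigma_t=\sigma_0+t\nu$ and fix $r>0$. For each $t\neq0$ there is a Dehn twist or inverse Dehn twist $D_t$, supported in $\{|p|\leq2r\}$, such that $(D_t)_*\sigma_t=\sigma_{-t}$ on $\{|p|\leq r\}$. As $t\to0$, $D_t$ converges smoothly to the identity on $\{|p|\geq r/2\}$.
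\end{lemma}

\begin{proof}
Let $\sigma_0=-d((p\times q)\cdot dq)$. For $t\neq0$ the map
\[
z_t(q,p)=tq+p+i\,q\times p
\]
is a diffeomorphism onto the quadric $\{z\in\mathbb C^3:z\cdot z=t^2\}$. The quadric has the holomorphic symplectic form $(\xi\times z,\xi'\times z)\mapsto z\cdot(\xi\times\xi')$, whose moment map for $SO(3)$ is $z$. The moment maps of $\nu,\sigma_0,\omega$ are $q$, $p$ and $q\times p$. Generic orbits have codimension one, so an invariant form is determined by its moment map. Hence the holomorphic form pulls back to $\sigma_t+i\omega$. Its square is zero, also for $t=0$ by continuity.

The map $z_{-t}^{-1}\circ z_t$ therefore preserves $\omega$ and takes $\sigma_t$ to $\sigma_{-t}$. It fixes $q\times p$ and sends $q$ to
\[
\frac{(|p|^2-t^2)q-2tp}{|p|^2+t^2}.
\]
So it is the normalized geodesic flow through the angle $-2\arctan(t/|p|)$, which equals $\mp\pi$ on the zero section. Cutting off this angle between $|p|=r$ and $|p|=2r$ gives $D_t$.
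\end{proof}

\subsection{Spheres near a wall}

\begin{definition}
A form $\kappa_*\in\cK$ is a \emph{wall of level $\ell$} if there are embedded $\kappa_*$-holomorphic spheres $A,B$, meeting transversely in at least one point, such that every positive root $\delta$ with $\omega_1\cdot\delta\leq\ell$ and $c_\delta(\kappa_*)=0$ is a root of the pair $A,B$.
\end{definition}

In Proposition \ref{prop:degen}(b), the form $\kappa-c\omega_1$ is a wall of every level.

\begin{theorem}\label{thm:wall}
Let $\kappa_*$ be a wall of level $\ell$, and let $\alpha$ be a root of its pair with $\omega_1\cdot\alpha\leq\ell$.
\begin{enumerate}
\item[(a)] We have $c_\alpha(\kappa_*)=0$.
\item[(b)] The spheres $E_\alpha(A,B)$ and $E_\alpha(B,A)$ are Hamiltonian isotopic to positive spheres of types $(A,B)$ and $(B,A)$ respectively.
\item[(c)] For $\kappa$ near $\kappa_*$, every embedded $\kappa$-holomorphic sphere in class $\alpha$ is Hamiltonian isotopic to one of them.
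\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on the height, for all walls of level $\ell$ at once. Height one is Lemma \ref{lem:open}. Otherwise, put $\gamma=[A]$ and $\beta=[B]$, assume that $\alpha\cdot\gamma<0$, and let $\alpha'=s_\gamma\alpha$.

\smallskip\noindent\emph{Step 1: a segment of walls.}
Replacing each $\kappa$ by $u\kappa+v\omega$, for fixed functions $u>0$ and $v$, does not change $J_\kappa$. By Proposition \ref{prop:slope}(b) it preserves the zero sets of the $c_\delta$. So we may assume that $(\kappa_*+i\omega)^2=0$.

Choose a $J_{\kappa_*}$-invariant complement of $TA$ which equals $TB$ at the points of $A\cap B$. It is Lagrangian. Take a Weinstein neighbourhood of $A$ whose fibres are tangent to this complement, in which $B$ is a union of fibres, and for which $S^2\to A$ is conformal. Along $A$, each of $\kappa_*$ and $\sigma_0$ vanishes on $TA$ and on the complement, and pairs them by $\omega(j\cdot,\cdot)$, where $j$ is one of the two conformal complex structures on $TA$. After composing with the antipodal map if necessary, $\kappa_*=\sigma_0$ at all points of $A$.

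Let $\zeta$ be a cutoff function equal to $1$ near $A$, and put
\[
\kappa^s=\kappa_*+s\zeta(\sigma_0-\kappa_*),\qquad0\leq s\leq1.
\]
These forms vanish on $A$ and $B$, and they are as $C^0$-close to $\kappa_*$ as we like if the support of $\zeta$ is thin. By \eqref{eq:finite}, only finitely many $c_\delta$ with $\omega_1\cdot\delta\leq\ell$ have a zero in a small $C^0$-neighbourhood of $\kappa_*$. By their continuity, each $\kappa^s$ is a wall of level $\ell$ with pair $A,B$.

Choose $r$ with $\zeta=1$ on $\{|p|\leq3r\}$. Let $\psi:X\to[0,1]$ vanish on $\{|p|\leq2r\}$ and equal $1$ outside $\{|p|<3r\}$.

\smallskip\noindent\emph{Step 2: reflection.}
Let $\eta>0$ be small. By Lemma \ref{lem:generic} with $d=0$, we can perturb $\pm\eta\psi$ outside $\{|p|\leq3r\}$ to functions $\varphi_+\geq0\geq\varphi_-$ such that all holomorphic spheres for $\kappa^1+\varphi_\pm\omega_1$ lie in $\{|p|\leq3r\}$. Since $\alpha'$ is not a multiple of $\gamma$, the function $c_{\alpha'}$ is nonzero at these two forms. By induction $c_{\alpha'}(\kappa^1)=0$, so by Proposition \ref{prop:slope}(c) the two values have opposite signs. Hence, for each small $t\neq0$, there is a convex combination $\varphi$ of $\varphi_\pm$ such that $c_{\alpha'}$ vanishes at
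\[
\kappa_t=\kappa^1+t\zeta\nu+\varphi\omega_1.
\]
The form $(D_t)_*\kappa_t$ equals $\sigma_{-t}$ on $\{|p|\leq r\}$, and it tends smoothly to $\kappa^1$ as $\eta,t\to0$.

With $t$ fixed, choose $\kappa'$ very close to $\kappa_t$ which has an embedded holomorphic sphere $L'$ in class $\alpha'$. Then $\kappa''=(D_t)_*\kappa'$ lies in $\cK$ near $\kappa^1$, and vanishes on the Lagrangian sphere $L=D_t(L')$. So $L$ is a positive sphere in class $\alpha$. Its grading is the one induced by $D_t$, since it agrees with $L'$ away from $A$. Letting $\eta,t\to0$ gives $c_\alpha(\kappa^1)=0$. Shrinking the support of $\zeta$ then proves (a).

The forms $\kappa'$ and $\kappa''$ have opposite signs on $A$. Choose the sign of $t$ so that $\kappa'_A>0>\kappa''_A$. By Lemma \ref{lem:vanish}, $\Hom(A,L')=0$ and $\Hom(L,A)=0$. The first equation, Lemma \ref{lem:homs} and induction give $L'\simeq E_{\alpha'}(B,A)$. Since $\gamma\cdot\alpha'>0$, we have
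\[
\Hom(T_AL',A)^*\cong\Hom^2(A,T_AL')\cong\Hom^1(A,L')\neq0.
\]
So the second equation shows that $D_t=T_A^{-1}$. Thus $L\simeq E_\alpha(A,B)$, and it has type $(A,B)$ by Lemma \ref{lem:BGP}. In particular $\Hom(L,B)\neq0$, so $c_\gamma(\kappa'')<0\leq c_\beta(\kappa'')$.

In the same way, the other sign of $t$ gives $L\simeq E_\alpha(B,A)$, of type $(B,A)$, and $c_\gamma(\kappa'')>0\geq c_\beta(\kappa'')$. This proves (b).

\smallskip\noindent\emph{Step 3: all nearby spheres.}
Let $\kappa$ be near $\kappa_*$ and suppose that $L_\alpha(\kappa)$ exists. After a small perturbation, $c_\beta(\kappa)\neq c_\gamma(\kappa)$. Choose $\kappa''$ near $\kappa^1$ as in Step 2, with the same sign of $c_\beta-c_\gamma$. Near the segment $\{\kappa^s\}$, the function $c_\beta-c_\gamma$ is smooth and has positive derivative in the direction $\psi\omega_1$, by Lemma \ref{lem:open}. We can therefore correct the straight path from $\kappa$ to $\kappa''$ by small multiples of $\psi\omega_1$ so that $c_\beta-c_\gamma$ is affine along it, and hence nowhere zero. Perturb this path to be generic. It is as close to the segment as we like.

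Suppose that $L_\alpha$ fails to exist somewhere on the path. Proposition \ref{prop:degen} gives a pair $A',B'$ there, with $c_{[A']}=c_{[B']}=c_\alpha$, such that $\alpha$ is a positive integer combination of their classes. By (a), applied to the walls $\kappa^s$, the value $c_\alpha$ is close to zero. So $[A']$ and $[B']$ are roots of the pair $A,B$, of smaller height than $\alpha$. By induction at the walls $\kappa^s$, each of $A',B'$ has type $(A,B)$ or $(B,A)$. By Lemma \ref{lem:homs} their classes are $\beta$ and $\gamma$, which contradicts $c_\beta\neq c_\gamma$.

Hence $L_\alpha(\kappa)\simeq L_\alpha(\kappa'')$, which proves (c).
\end{proof}

\begin{corollary}\label{cor:side}
Let $\kappa$ be generic and near $\kappa_*$, with $c_{[A]}(\kappa)<c_{[B]}(\kappa)$. For the roots $\alpha=a[A]+b[B]$ in Theorem \ref{thm:wall}, we have $L_\alpha(\kappa)\simeq E_\alpha(A,B)$, and $c_\alpha(\kappa)$ is strictly increasing in $b/a$.
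\end{corollary}

\begin{proof}
If $a,b\geq1$ and $L_\alpha(\kappa)$ had type $(B,A)$, then Lemma \ref{lem:homs}(a) and \eqref{eq:order} would give $c_{[B]}\leq c_\alpha\leq c_{[A]}$. So all these spheres have type $(A,B)$, and the same two facts give their order.
\end{proof}

By Lemma \ref{lem:open}, both signs of $c_{[A]}-c_{[B]}$ occur arbitrarily near $\kappa_*$.

\begin{proposition}[The first wall]\label{prop:first}
Let $L$ be a positive sphere in class $\alpha$ whose slope takes values in a bounded open interval $I$. Then $L$ is Hamiltonian isotopic either to a special Lagrangian, or to $E_\alpha(A,B)$, where $\alpha$ has height at least two and $A,B$ is the pair of a wall $\kappa_*$ of every level. All complex lines of $J_{\kappa_*}$ have slope in $I$.

Consequently, $L$ is an iterated extension of special Lagrangian spheres with slopes in $I$, whose classes add up to $\alpha$.
\end{proposition}

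\begin{proof}
Extend $\tan\theta_L$ to $F:X\to[u,v]\subset I$ and put $\kappa_s=\omega_2-(1-s)F\omega_1$. By Proposition \ref{prop:slope}(c), $su\leq c_\alpha(\kappa_s)\leq sv$. So the complex lines for $\kappa_s-c_\alpha(\kappa_s)\omega_1$ have slope in $[u,v]$.

If $L_\alpha(\omega_2)$ does not exist, we lengthen the path as follows. Lemma \ref{lem:compact} gives a positive root $\gamma$ with $\alpha\cdot\gamma<0$, $\omega_1\cdot\gamma<\omega_1\cdot\alpha$ and $\mu(\gamma)=\mu(\alpha)$. By Proposition \ref{prop:slope}(d), we can continue the path through closed forms near $\omega_2$ so that $c_\gamma-c_\alpha$ takes both signs.

Now perturb the path to be generic. If $L_\alpha$ fails to exist somewhere, apply Proposition \ref{prop:degen} and Theorem \ref{thm:wall} at the first such point, and name the two spheres in the appropriate order. This must happen on a lengthened path. Indeed, at a point where $c_\gamma=c_\alpha$ and $L_\alpha$ exists, Proposition \ref{prop:degen} would give either $\alpha\cdot\gamma\geq0$ or $\omega_1\cdot\gamma>\omega_1\cdot\alpha$. If $L_\alpha$ exists throughout, then $L\simeq L_\alpha(\omega_2)$, which is special.

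The last claim follows by induction on $\omega_1\cdot\alpha$, using \eqref{eq:finite}.
\end{proof}

\section{Harder--Narasimhan filtrations}\label{sec:HN}

Call an object $E$ \emph{rigid} if $\Hom^1(E,E)=0$. We use Mukai's lemma (see \cite[\S2]{HMS08}): if $E_1\to E\to E_2$ is exact, $\Hom^{\leq0}(E_1,E_2)=0$ and $E$ is rigid, then $E_1$ and $E_2$ are rigid. Indeed, in the spectral sequence computing $\Hom^*(E,E)$, the only differentials involving $\Hom^1(E_i,E_i)$ come from $\Hom(E_1,E_2)$ or go to its dual.

\begin{lemma}\label{lem:refilter}
Let $A,B$ be the pair of a wall of every level, and let $M$ be a rigid iterated extension of copies of $A$ and $B$. Then $M$ is an iterated extension of spheres $E_\delta(A,B)$, with the same total class, ordered so that the ratio $b/a$ of $\delta=a[A]+b[B]$ is nonincreasing.
\end{lemma}

\begin{proof}
The iterated extensions of $A$ and $B$, together with $0$, form an abelian category of finite length with simple objects $A,B$. Consider stability in it for the slope $b/(a+b)$. Every object has a filtration by stable objects of nonincreasing slope.

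The stable factors of a rigid object are rigid. To see this, split off its first Harder--Narasimhan factor or, if it is semistable, a maximal subobject built from copies of one stable subobject of the same slope. By Mukai's lemma and induction we reduce to a rigid object built from copies of one stable object $G$. It has positive Euler form, so $\chi(G,G)>0$. As the Euler form is even and $\Hom(G,G)$ is one-dimensional, $G$ is rigid and its class is a root $\delta$.

We show by induction on the height that $G\cong E_\delta(A,B)$. If $E_\delta(A,B)$ were not semistable, its first stable factor would be some $E_{\delta'}(A,B)$ of greater slope. This contradicts Corollary \ref{cor:side} and \eqref{eq:order}. Now $\chi(G,E_\delta(A,B))=2$, so there is a nonzero map between these objects in one direction. One is stable, the other is semistable, and they have the same class. Hence the map is an isomorphism.
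\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HN}]
Let $\alpha=[L]$. Call a generic form $\kappa$ \emph{good} if $L$ is an iterated extension of spheres $L_{\delta_1}(\kappa),\dots,L_{\delta_n}(\kappa)$ with $\sum\delta_i=\alpha$ and $c_{\delta_1}(\kappa)\geq\dots\geq c_{\delta_n}(\kappa)$. A generic form close to one vanishing on $L$ is good. We claim that every generic form is good.

Consider a generic path $\kappa_s$. By \eqref{eq:ends} and Lemma \ref{lem:vanish}, at a good form the numbers $c_{\delta_i}(\kappa)$ lie between $\min\kappa_L$ and $\max\kappa_L$. So only finitely many roots can occur along the path. It suffices to show that if $s,s'$ are close to a given $s_*$, with $\kappa_s$ good and $\kappa_{s'}$ generic, then $\kappa_{s'}$ is good.

Group the factors at $\kappa_s$ according to the value $c=c_{\delta_i}(\kappa_{s_*})$. The groups are consecutive, and there are no morphisms of degree at most zero from an earlier group to a later one. By Mukai's lemma, the object $M$ formed by each group is rigid. Apply Proposition \ref{prop:degen} to $\kappa_{s_*}$ and $c$. In case (a), $M$ is a direct sum of spheres which persist to $\kappa_{s'}$, and we reorder them. In case (b), name the pair so that $c_{[A]}(\kappa_{s'})<c_{[B]}(\kappa_{s'})$. By Theorem \ref{thm:wall}, $M$ is an iterated extension of copies of $A$ and $B$. Lemma \ref{lem:refilter} and Corollary \ref{cor:side} then filter it by spheres $L_\delta(\kappa_{s'})$ in the correct order, all with $c_\delta(\kappa_{s_*})=c$. The order between groups is unchanged, by continuity. This proves the claim.

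Now let generic forms $\kappa$ tend to $\omega_2$. On a subsequence the roots $\delta_i$ are fixed, and then $\mu(\delta_1)\geq\dots\geq\mu(\delta_n)$. The slope of $L_{\delta_i}(\kappa)$ converges uniformly to $\mu(\delta_i)$. By Proposition \ref{prop:first} and \eqref{eq:finite}, this sphere is eventually an iterated extension of special Lagrangian spheres of slope exactly $\mu(\delta_i)$. This gives the filtration. The bounds on its phases follow from \eqref{eq:ends} and Lemma \ref{lem:vanish}.
\end{proof}

\section{Signs of roots}\label{sec:signs}

For a positive root $\alpha$, let $N(\alpha)$ be the set of positive roots $\delta\neq\alpha$ such that $-s_\alpha\delta$ is positive. They all satisfy $\alpha\cdot\delta<0$. The positive roots in a rank two sublattice lie in a half-plane, and we order them by angle.

\begin{proposition}\label{prop:ranktwo}
Let $R\subset\Lambda$ be a primitive sublattice of rank two.
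\begin{enumerate}
\item[(a)] For every $\kappa\in\cK$, the function $\delta\mapsto c_\delta(\kappa)$ is weakly monotone on the positive roots in $R$.
\item[(b)] If the classes of a pair lie in $R$, then every positive root in $R$ is a root of that pair.
\item[(c)] Let $\alpha,\delta\in R$ with $\delta\in N(\alpha)$, and let $\kappa$ be generic with $c_\delta(\kappa)<c_\alpha(\kappa)$. Then $\Hom(S,L_\alpha(\kappa))\neq0$ for every positive sphere $S$ in class $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (a) we may take $\kappa$ generic. A counterexample to any of the three statements involves finitely many spheres. By Lemmas \ref{lem:shrink} and \ref{lem:open} it persists when we shrink the lattice to $R$, and then perturb $\kappa$ to be generic again. So we may assume that $\Lambda=R$ and that no root is orthogonal to $\omega_1$.

In (c), we have $\Hom^2(L_\delta(\kappa),L_\alpha(\kappa))=0$ by \eqref{eq:order}, and the Euler form is positive. So the conclusion holds whenever $S\simeq L_\delta(\kappa)$.

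Suppose first that no two positive roots have positive product. Then (b) is vacuous, and case (b) of Proposition \ref{prop:degen} never occurs. So homologous positive spheres are Hamiltonian isotopic, which gives (c). For (a) we may assume that there are at least three positive roots. No two are then orthogonal, so their values $c_\delta$ never coincide along a generic path. The order of any three is therefore the same as near a closed form for which their values differ, and there it is monotone by Proposition \ref{prop:slope}(d).

Suppose next that two positive roots have positive product. The root system is then of type $A_2$ or infinite dihedral, and $\omega_1$ lies in a Weyl chamber. So the positive roots are nonnegative integer combinations of two simple roots $\beta,\gamma$ with $\beta\cdot\gamma\geq1$.

The class $(\omega_1\cdot\gamma)\beta-(\omega_1\cdot\beta)\gamma$ has negative square and is of type $(1,1)$ for $I_2$. It therefore takes both signs on the positive cone of $I_2$. This is the K\"ahler cone, since no root is orthogonal to $\omega_1$. Hence $c_\beta-c_\gamma$ takes both signs on $\cK$, and vanishes somewhere on a generic path. This gives a wall of every level whose pair $A,B$ has the classes $\beta,\gamma$.

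We claim that every positive sphere is Hamiltonian isotopic to some $E_\alpha(A,B)$ or $E_\alpha(B,A)$, and argue by induction on the height. Follow the sphere along a generic path ending near this wall. If it survives, Theorem \ref{thm:wall} applies. If not, it is some $E_\alpha(A',B')$, where $A',B'$ have smaller height. By induction and Lemma \ref{lem:homs}, the spheres $A',B'$ are Hamiltonian isotopic to $A,B$ in some order. This proves the claim.

Now (b) follows from Lemma \ref{lem:homs}. The proof of Corollary \ref{cor:side} applies to every generic $\kappa$. It gives (a), and shows that all the spheres $L_\delta(\kappa)$ have a common type. In (c), the root $\alpha$ is not simple because $N(\alpha)$ is nonempty. If $S\not\simeq L_\delta(\kappa)$, then $\delta$ is not simple either, and $S$ has the opposite type to $L_\alpha(\kappa)$. So Lemma \ref{lem:homs}(b) applies.
\end{proof}

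\begin{definition}
Let $L$ be a positive sphere in class $\alpha$. For $\delta\in N(\alpha)$, put $\eps_L(\delta)=-1$ if $\Hom(S,L)\neq0$ for every positive sphere $S$ in class $\delta$, and $\eps_L(\delta)=1$ otherwise. Put $\eps_L(\alpha)=0$ and $\eps_L(-\delta)=-\eps_L(\delta)$.
\end{definition}

These signs depend only on $\alpha$ and on the isomorphism class of $L$ in $\cF$.

\begin{corollary}\label{cor:signs}
If $\kappa_L=0$, $\delta\in N(\alpha)$ and $c_\delta(\kappa)\neq0$, then $\eps_L(\delta)=\sign c_\delta(\kappa)$.
\end{corollary}

\begin{proof}
Perturb $\kappa$ to be generic. If $c_\delta<c_\alpha$, use Proposition \ref{prop:ranktwo}(c). If $c_\delta>c_\alpha$, then $\Hom(L_\delta(\kappa),L)=0$ by \eqref{eq:order}.
\end{proof}

\section{Vanishing cycles}\label{sec:vanishing}

\subsection{The period domain}

Let $V=[\omega]^\perp\subset H^2(X,\R)$, which has signature $(2,19)$, and put $x_0=[\omega_1]$. Let $\cP$ be the space of pairs $(x,y)$ spanning a positive definite plane in $V$, oriented in the same way as $(x_0,[\omega_2])$. For fixed $x$ with $x^2>0$, the set of $y$ with $(x,y)\in\cP$ is nonempty and convex. Say that a root is orthogonal to $(x,y)$ if it is orthogonal to both vectors. Only finitely many roots are orthogonal to points of a given compact subset of $\cP$. Let $\cP^\circ$ consist of the points orthogonal to no root.

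By the Torelli theorem, surjectivity of the period map and Yau's theorem, $\cP^\circ$ carries a smooth family of marked hyperk\"ahler K3 surfaces. Over $(x,y)$ the class $[\omega]$ is the given one, $[\omega_2]$ is a positive multiple of $y$, and $[\omega_1]$ is a positive multiple of the projection of $x$ to $y^\perp$. Moser's theorem lets us \emph{transport} Lagrangian spheres along paths in $\cP^\circ$. Up to Hamiltonian isotopy, the result depends only on the homotopy class of the path. If $y$ is constant along the path, then only the K\"ahler class of $I_1$ moves, so $I_1$, $\omega_2$ and $\omega$ are unchanged. Changing the marking identifies the fibres over $(x,y)$ and $(s_\delta x,s_\delta y)$.

The next lemma is the Picard--Lefschetz formula. We include a proof because its sign matters.

\begin{lemma}\label{lem:PL}
Let $(m,y)\in\cP$ be orthogonal to $\pm\gamma$ and to no other root, and put $v=-\gamma/2$.
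\begin{enumerate}
\item[(a)] Over each nearby point of $\cP^\circ$, the class $\gamma$ contains a special Lagrangian sphere $S$. These spheres are related by transport.
\item[(b)] For $e=\pm1$ and small $\rho>0$, transport along $(m+\rho\cos s\,v,\ y+e\rho\sin s\,v)$, $0\leq s\leq\pi$, followed by the identification $s_\gamma$, is symplectically isotopic to $T_S^{-e}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The class $\gamma$ is represented by a complex curve whose area tends to zero as we approach $(m,y)$. If it were reducible along a sequence, a component of negative square would give another root orthogonal to $(m,y)$. So it is an embedded sphere, and it varies smoothly by Lemma \ref{lem:open}.

(b) The statement is locally constant on the connected set of such points $(m,y)$. So we may assume that $m\perp y$ and that $y$ alone is orthogonal to no other root. Replace the half-circle by the three segments through
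\[
(m+\rho v,y),\quad(m+\rho v,y+tv),\quad(m-\rho v,y+tv),\quad(m-\rho v,y),
\]
where $t$ is small and has sign $e$. Let $Y_t$ be the surface over $(m+\rho v,y+tv)$, with complex structure $I_1$. The sphere $S$ is a $(-2)$-curve in $Y_0$.

Transport along the middle segment is trivial. So our map is the isomorphism $Y_t\to Y_{-t}$ inducing $s_\gamma$, composed with the Moser identifications $Y_{\pm t}\cong Y_0$. This isomorphism comes from the flop of $S$, and so tends to the identity away from $S$ as $t\to0$ \cite{Ati58,BR75}. Since $H^1(X\setminus S,\R)=0$, our map is symplectically isotopic to one supported in a Weinstein neighbourhood of $S$. By \cite{Sei98}, every compactly supported symplectomorphism of $T^*S^2$ is isotopic to a power of the Dehn twist. So our map is $T_S^j$ for some $j$.

To find $j$ we transport gradings. A complex line at a point away from $S$ has angle $0$ throughout, so we obtain the graded lift used in (F3). At the first corner the special sphere has $e\theta\in(0,\pi)$. This inequality persists along the middle segment, where $\omega_2$ is fixed. By the degree formula it also holds for the isomorphic special sphere at the second corner. Hence $S$ returns with angle $e\pi$. So $T_S^jS=S[e]$, and $j=-e$.
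\end{proof}

\subsection{Lifts}

A \emph{sign function} is an odd function $\eps$ from the roots to $\{-1,0,1\}$. It is \emph{planar} if, on every finite set of roots contained in a plane, it is the sign of a linear functional. An \emph{$\eps$-lift} of a set $Q\subset V$ is a continuous map $y:Q\to V$ such that $(x,y(x))\in\cP$ and
\[
\sign(y(x)\cdot\delta)=\eps(\delta)\quad\text{for every root $\delta$ with }x\cdot\delta=0.
\]
Any two $\eps$-lifts are linearly homotopic through $\eps$-lifts.

\begin{lemma}\label{lem:lift}
Let $\eps$ be planar and vanish exactly on $\pm\alpha$. Let $Q\subset\{x^2>0\}$ be a compact convex polygon such that the roots orthogonal to any one of its points lie in a plane. Let $\Gamma\subset Q$ be a connected finite union of segments containing the vertices of $Q$. Suppose that each segment has a lift for a sign function which differs from $\eps$ on finitely many roots. Then $Q$ has an $\eps$-lift.
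\end{lemma}

\begin{proof}
Let $y_0:Q\to V$ be any continuous map with $(x,y_0(x))\in\cP$. Its graph, together with the linear homotopies to the lifts of the segments, is a compact subset of $\cP$. Discard the finitely many roots orthogonal to a point of this set, and those on which the sign functions differ. If the hyperplane of a remaining root $\delta$ meets $Q$, then it meets $\Gamma$. Since $Q\cap\delta^\perp$ is connected, $y_0(x)\cdot\delta$ has sign $\eps(\delta)$ on all of it. Using one more linear homotopy, we obtain:
\begin{itemize}
\item[$(*)$] if $x\in Q$ and $(x,y)\in\cP$, then $\sign(y\cdot\delta)=\eps(\delta)$ for all but finitely many of the roots whose hyperplanes meet a small neighbourhood of $x$ in $Q$.
\end{itemize}

Fix $x$ and consider the roots orthogonal to it. They generate a discrete reflection group of the Lorentzian space $x^\perp$. Let $\eps_\pm$ be the planar sign functions obtained from $\eps$ by giving $\alpha$ the sign $\pm1$. Choose $y_\pm$, with $(x,y_\pm)\in\cP^\circ$, whose signs on these roots disagree with $\eps_\pm$ as few times as possible. This number is finite by $(*)$.

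Every root which is positive on $y_\pm$ is a nonnegative combination of the simple roots of its chamber. By planarity, if there is a disagreement then there is one at a simple root. Reflecting $y_\pm$ in that root removes this disagreement and creates no other. So there is none, and a convex combination $y$ of $y_+$ and $y_-$ has exactly the signs $\eps$ on the roots orthogonal to $x$.

By $(*)$, the constant map $y$ is an $\eps$-lift near $x$. A partition of unity completes the proof.
\end{proof}

\subsection{The vanishing path of a positive sphere}

In this subsection we assume that
\begin{equation}\label{eq:irrational}
x_0\cdot\lambda\neq0\quad\text{for all nonzero }\lambda\in\Lambda.
\end{equation}
For $\kappa\in\cK$, let $\eps_\kappa$ be the sign function equal to $\sign c_\delta(\kappa)$ on positive roots. By Proposition \ref{prop:ranktwo}(a), it is planar when $\kappa$ is generic.

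For a positive root $\alpha$, let $m_\alpha$ be the midpoint of $x_0$ and $s_\alpha x_0$. On the segment between any $x$ and $s_\alpha x$ the square is at least $x^2$, because $\alpha^2<0$. The only roots orthogonal to $m_\alpha$ are $\pm\alpha$, by \eqref{eq:irrational}. A positive root orthogonal to another point of $[x_0,m_\alpha]$ lies in $N(\alpha)$. So it makes sense to speak of $\eps_L$-lifts of $[x_0,m_\alpha]$. Away from $m_\alpha$ they are paths in $\cP^\circ$. By convexity, all the fibres over points $(x_0,y)$ are identified with $(X,\omega)$ by transport.

\begin{theorem}\label{thm:path}
Let $L$ be a positive sphere in class $\alpha$. Then $[x_0,m_\alpha]$ has an $\eps_L$-lift. Transport along any such lift takes $L$ to the special Lagrangian sphere of Lemma \ref{lem:PL}(a) near the endpoint.
\end{theorem}

\begin{proof}
By linear homotopy and Lemma \ref{lem:PL}(a), it is enough to treat one lift. Fix a bounded open interval containing the slope of $L$. We use induction on $\omega_1\cdot\alpha$ among spheres with slope in this interval, and apply Proposition \ref{prop:first}.

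\smallskip\noindent\emph{The special case.}
Suppose that $L$ is special. Let $y$ be the class of $\kappa=\omega_2-\mu(\alpha)\omega_1$, so that $L$ is an irreducible curve for the complex structure $J_\kappa$. Reflection in an irreducible $(-2)$-curve permutes the other effective roots. Hence $y\cdot\delta\neq0$ for $\delta\in N(\alpha)$, and $\eps_L(\delta)=\sign(y\cdot\delta)$ by Corollary \ref{cor:signs}. Along $[x_0,m_\alpha]$ the product $x\cdot y$ is constant and $x^2\geq x_0^2$. So the constant map $y$ is an $\eps_L$-lift, and $L$ remains special along it.

\smallskip\noindent\emph{Signs at a wall.}
Otherwise $L$ is one of the two spheres \eqref{eq:E} for a wall $\kappa_*$ of every level. Name its pair so that $\gamma=[A]$ satisfies $\alpha\cdot\gamma<0$. Put $e=-1$ if $L\simeq E_\alpha(A,B)$ and $e=1$ if $L\simeq E_\alpha(B,A)$. Let $\alpha'=s_\gamma\alpha$ and $L'=T_A^{-e}L$.

By Corollary \ref{cor:side} there are generic forms $\kappa_n,\kappa_n'\to\kappa_*$, on opposite sides of the wall, with
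\[
L_\alpha(\kappa_n)\simeq L,\qquad L_{\alpha'}(\kappa_n')\simeq L',\qquad c_\alpha(\kappa_n)=c_{\alpha'}(\kappa_n')=0.
\]
The induction hypothesis applies to $A$ and to $L_{\alpha'}(\kappa_n')$ for large $n$. We identify the latter with $L'$.

Let $R$ be the primitive lattice of rank two containing $[A]$ and $[B]$. Outside $R$, the function $\eps_{\kappa_*}$ is nonzero, and $\eps_{\kappa_n}$ and $\eps_{\kappa_n'}$ both converge to it pointwise. It is $s_\gamma$-invariant there, by Proposition \ref{prop:ranktwo}(a), since $c_\gamma(\kappa_*)=0$. On $R$, Proposition \ref{prop:ranktwo} and Corollary \ref{cor:side} show that $\eps_{\kappa_n}$ is the sign of a functional which vanishes at $\alpha$ and has sign $e$ at $\gamma$. Similarly, $\eps_{\kappa_n'}$ is the sign of a functional which vanishes at $\alpha'$ and has sign $-e$ at $\gamma$.

So $\eps_{\kappa_n}$ converges pointwise to a planar sign function $\eps$ vanishing exactly on $\pm\alpha$, and $\eps_{\kappa_n'}$ converges to $\eps\circ s_\gamma$. By planarity, $\eps$ is $s_\alpha$-invariant. By Proposition \ref{prop:ranktwo}(b), $N(\gamma)$ is disjoint from $R$. Corollary \ref{cor:signs} now gives
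\begin{equation}\label{eq:three}
\eps=\eps_L\text{ on }N(\alpha),\qquad\eps\circ s_\gamma=\eps_{L'}\text{ on }N(\alpha'),\qquad\eps=\eps\circ s_\gamma=\eps_A\text{ on }N(\gamma).
\end{equation}

\smallskip\noindent\emph{A lift of a trapezium.}
Put $x_1=s_\gamma x_0$ and $m_1=s_\gamma m_{\alpha'}$. Then $x_1\cdot\alpha=x_0\cdot\alpha'>0$, and $m_1$ is the midpoint of $x_1$ and $s_\alpha x_1$. Let $\Gamma$ be the broken line through $x_0,x_1,s_\alpha x_1,s_\alpha x_0$, and let $Q$ be its convex hull. We have $x^2\geq x_0^2$ on $Q$.

The roots orthogonal to a point of $Q$ lie in a plane. Otherwise a nonzero integer combination of them would be orthogonal to $\alpha$ and $\gamma$, hence to $x_0$, contrary to \eqref{eq:irrational}. The line $\Gamma$ is a union of images of $[x_0,m_\gamma]$ and $[x_0,m_{\alpha'}]$ under products of $s_\gamma$ and $s_\alpha$. By induction and \eqref{eq:three}, each piece has a lift with the signs $\eps$, except at $\pm\gamma$ and $\pm s_\alpha\gamma$. Lemma \ref{lem:lift} therefore gives an $\eps$-lift $y$ of $Q$. Its restriction to $[x_0,m_\alpha]$ is an $\eps_L$-lift.

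\smallskip\noindent\emph{Transport.}
Take an $\eps_A$-lift of $[x_0,m_\gamma]$ and extend it by $s_\gamma$ to a map $\hat y$ on $[x_0,x_1]$. By \eqref{eq:three}, it becomes an $\eps$-lift after a small detour near $m_\gamma$, namely the half-circle of Lemma \ref{lem:PL}(b) with sign $e$. By induction, transport along the first half of $\hat y$ takes $A$ to the sphere $S$ of that lemma. Under the identification $s_\gamma$, the second half undoes the first. Hence transport along $y|_{[x_0,x_1]}$, followed by $s_\gamma$, is $T_A^{-e}$. It takes $L$ to $L'$.

By \eqref{eq:three}, $s_\gamma$ takes $y|_{[x_1,m_1]}$ to an $\eps_{L'}$-lift. So, by induction, transport from $x_0$ through $x_1$ takes $L$ to the special sphere in class $\alpha$ near $m_1$.

The convex set $Q\cap\{x\cdot\alpha>0\}$ lifts into $\cP^\circ$, so transport over it is independent of the path. Over its edge $[m_1,m_\alpha]$ the lift is orthogonal only to $\pm\alpha$. By Lemma \ref{lem:PL}(a), transport just inside this edge takes the special sphere near $m_1$ to the special sphere near $m_\alpha$. This completes the induction.
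\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Perturb the K\"ahler class of $I_1$ and then rotate $\Omega$ slightly. This leaves the form $\omega$ unchanged and keeps the given spheres positive. A generic such perturbation satisfies \eqref{eq:irrational}. Part (a) is now Theorem \ref{thm:path}. In part (b), the two spheres have the same signs $\eps_L$. So they are transported along the same path to the same sphere.
\end{proof}

\section{The Thomas conjecture}\label{sec:thomas}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ be stable and take the filtration of Theorem \ref{thm:HN}. If $n\geq2$, the cone $L_2$ of $S_1\to L$ is an iterated extension of $S_2,\dots,S_n$ with $\tau(S_1)\geq\tau(L_2)$, contrary to stability. So $L\cong S_1$ and $[L]=[S_1]$. By Theorem \ref{thm:rigid}(b), $L$ is Hamiltonian isotopic to $S_1$. The special Lagrangian is unique because it is an irreducible complex curve of negative self-intersection.

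Conversely, suppose that $L$ is Hamiltonian isotopic to a special Lagrangian $S$. Then $S$ is positive, and $L\cong S$ with no shift, by Lemma \ref{lem:vanish}. Suppose that $L_1\to L\to L_2$ destabilizes $L$, and let $S_1$ be the first factor of $L_1$ in Theorem \ref{thm:HN}. Then $\tau(S_1)\geq\tau(L_1)\geq\tau(S)$, and $S_1\neq S$ because $\omega_1\cdot[S_1]<\omega_1\cdot[L]$. By \eqref{eq:ends} and the vanishing of $\Hom^{-1}(S_1,L_2)$, we have $\Hom(S_1,S)\neq0$.

Add to $\omega_2$ a small form $\psi\omega_1$, where $\psi\geq0$ is a bump function at a point of $S_1\setminus S$. By Lemma \ref{lem:open}, this makes $c_{[S_1]}>c_{[S]}$, which contradicts \eqref{eq:order}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
A connected sum as in the statement gives a destabilizing triangle. For the converse, let $L$ be an unstable sphere in class $\alpha$. Choose a generic $\kappa$ with $L_\alpha(\kappa)\simeq L$ and $c_\alpha(\kappa)=0$. The signs of the $c_\delta(\kappa)$ define a planar sign function $\eps$ on the finite root system of $\Lambda$.

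In any chamber, every positive root which is not simple is a sum of two positive roots. So the reflection argument in Lemma \ref{lem:lift} shows that $\eps$ is the sign of a linear functional on $\Lambda$. Since $\Lambda$ is negative definite, the positive cone of $I_2$ contains a class orthogonal to $\Lambda$. We can perturb it to a class $y$ with $\sign(y\cdot\delta)=\eps(\delta)$ for all roots. No root is orthogonal to $\omega_1$, so $y$ is the class of a K\"ahler form $\kappa_0\in\cK$.

The sphere $L_\alpha(\kappa_0)$ exists by Lemma \ref{lem:compact}. It has the same signs as $L$ by Corollary \ref{cor:signs}. There are only finitely many roots, so this remains true after a small perturbation of the triple, with $\omega$ fixed, which achieves \eqref{eq:irrational}. Hence $L\simeq L_\alpha(\kappa_0)$ by Theorem \ref{thm:path}.

Now repeat the proof of Proposition \ref{prop:first} with the segment from $\kappa_0$ to $\omega_2$. By Theorem \ref{thm:main}, we must meet a wall. Its spheres meet once, because $\Lambda$ is negative definite. So $L\simeq A\#B$. The function $c_{[A]}-c_\alpha$ vanishes at the wall. It is negative just before the wall by Corollary \ref{cor:side}, and hence at $\kappa_0$ by Corollary \ref{cor:signs}.

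Let the generic paths converge to the segment, and pass to a subsequence on which $[A]$ is fixed. On the segment, $c_{[A]}-c_\alpha$ is affine by Proposition \ref{prop:slope}(d). It is negative at $\kappa_0$ and vanishes somewhere, so it is nonnegative at $\omega_2$. Thus $\tau(A)\geq\tau(L)\geq\tau(B)$.
\end{proof}

\begin{thebibliography}{BHPV04}

\bibitem[Ati58]{Ati58} M.~F. Atiyah, \emph{On analytic surfaces with double points}, Proc. Roy. Soc. London Ser. A \textbf{247} (1958).

\bibitem[BHPV04]{BHPV04} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[BR75]{BR75} D. Burns and M. Rapoport, \emph{On the Torelli problem for k\"ahlerian K-3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{8} (1975).

\bibitem[DST23]{DST23} W. Dana, D.~E. Speyer and H. Thomas, \emph{Shard modules}, arXiv:2303.16332.

\bibitem[Don00]{Don00} S.~K. Donaldson, \emph{Polynomials, vanishing cycles and Floer homology}, in Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000.

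\bibitem[EP93]{EP93} Y. Eliashberg and L. Polterovich, \emph{Unknottedness of Lagrangian surfaces in symplectic 4-manifolds}, Int. Math. Res. Not. (1993).

\bibitem[Gob18]{Gob18} T. Gobet, \emph{Dual Garside structures and Coxeter sortable elements}, arXiv:1802.05418.

\bibitem[Hin12]{Hin12} R. Hind, \emph{Lagrangian unknottedness in Stein surfaces}, Asian J. Math. \textbf{16} (2012).

\bibitem[Huy16]{Huy16} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[HMS08]{HMS08} D. Huybrechts, E. Macr\`i and P. Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. \textbf{144} (2008).

\bibitem[IS99]{IS99} S. Ivashkovich and V. Shevchishin, \emph{Structure of the moduli space in a neighborhood of a cusp-curve and meromorphic hulls}, Invent. Math. \textbf{136} (1999).

\bibitem[Joy15]{Joy15} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. \textbf{2} (2015).

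\bibitem[KS26]{KS26} A. Kapota and J.~P. Solomon, \emph{Toward the abelian category of positive Lagrangians}, arXiv:2611.17282.

\bibitem[Li22]{Li22} Y. Li, \emph{Thomas--Yau conjecture and holomorphic curves}, arXiv:2203.01467.

\bibitem[LO20]{LO20} J.~D. Lotay and G. Oliveira, \emph{Special Lagrangians, Lagrangian mean curvature flow and the Gibbons--Hawking ansatz}, arXiv:2002.10391.

\bibitem[LO23]{LO23} J.~D. Lotay and G. Oliveira, \emph{Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry}, arXiv:2305.05744.

\bibitem[LSS22]{LSS22} J.~D. Lotay, F. Schulze and G. Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, arXiv:2208.11054.

\bibitem[MS12]{MS12} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[Oh11]{Oh11} Y.-G. Oh, \emph{Seidel's long exact sequence on Calabi--Yau manifolds}, Kyoto J. Math. \textbf{51} (2011).

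\bibitem[Sei98]{Sei98} P. Seidel, \emph{Symplectic automorphisms of $T^*S^2$}, arXiv:math/9803084.

\bibitem[Sei99]{Sei99} P. Seidel, \emph{Lagrangian two-spheres can be symplectically knotted}, J. Differential Geom. \textbf{52} (1999).

\bibitem[Sei00]{Sei00} P. Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France \textbf{128} (2000).

\bibitem[Sei08]{Sei08} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, in Lecture Notes in Math. \textbf{1938}, Springer, 2008.

\bibitem[Sei15]{Sei15} P. Seidel, \emph{Homological mirror symmetry for the quartic surface}, Mem. Amer. Math. Soc. \textbf{236} (2015).

\bibitem[SS20]{SS20} N. Sheridan and I. Smith, \emph{Symplectic topology of K3 surfaces via mirror symmetry}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[Sto26]{Sto26} J. Stoppa, \emph{A Thomas--Yau--Joyce result for Lagrangian spheres in K3 surfaces}, arXiv:2609.39554.

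\bibitem[Tho01]{Tho01} R.~P. Thomas, \emph{Moment maps, monodromy and mirror manifolds}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.

\bibitem[TY02]{TY02} R.~P. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem[Wu14]{Wu14} W. Wu, \emph{Exact Lagrangians in $A_n$-surface singularities}, Math. Ann. \textbf{359} (2014).

\end{thebibliography}

\end{document}
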